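\documentclass{amsart}
\usepackage{amssymb}

\def\co{\colon\thinspace}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\astd}{\alpha_{\mathrm{st}}}
\newcommand{\aot}{\alpha_{\mathrm{ot}}}
\newcommand{\areg}{\alpha_{\mathrm{reg}}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The Classification of Overtwisted Contact Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A contact sphere on a $3$-manifold is a coframe all of whose non-trivial
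constant linear combinations are contact forms. We introduce overtwisted
contact spheres and prove a relative and parametric $h$-principle for them.
On any closed, oriented $3$-manifold, each homotopy class of coframes
contains exactly one deformation class of overtwisted contact spheres.
Every contact sphere becomes overtwisted after a universal number of local
stabilisations.

It follows that an overtwisted contact structure belongs to a contact sphere
if and only if its Euler class vanishes, and that every closed spin
$4$-manifold fibred over the circle is locally conformally hypersymplectic.
\end{abstract}

\maketitle

\section{Introduction}
The structures studied in this paper were introduced by Geiges and
Gonzalo~\cite{gego95}.

\begin{definition}
Three $1$-forms $\alpha_1,\alpha_2,\alpha_3$ on a $3$-manifold constitute a
{\bf contact sphere} if
\[ \alpha_\xi:=\xi_1\alpha_1+\xi_2\alpha_2+\xi_3\alpha_3 \]
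is a contact form for each non-zero $\xi\in\R^3$. The contact sphere is
{\bf taut} if $\alpha_\xi\wedge d\alpha_\xi$ depends only on~$|\xi|$.
\end{definition}

Equivalently, every non-trivial linear combination of the $2$-forms
$d(e^t\alpha_i)$ on the product with $\R$ is symplectic. Such triples are
called hypersymplectic, cf.~\cite{dona06}. Tautness means that the triple is
hyperk\"ahler, and on closed manifolds this case is completely understood.

\begin{theorem}[Geiges--Gonzalo \cite{gego95,gego09}]
\label{thm:taut}
The closed $3$-manifolds carrying a taut contact sphere are the
left-quotients of $\SU(2)$. The associated hyperk\"ahler metric is flat, and
the moduli space of taut contact spheres is a point or a half-line.
\end{theorem}

This leaves the question of what contact spheres there are when tautness is
dropped. Contact circles, the analogous pairs of forms, exist on all closed,
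orientable $3$-manifolds~\cite{gego97}. The same paper contains non-taut
contact spheres, for instance on $S^1\times S^2$. Zessin~\cite{zess05} proved
that a principal circle bundle over a closed, orientable surface carries an
invariant contact sphere exactly when the base is~$S^2$. We know of no
earlier classification result for non-taut contact spheres on closed
manifolds.

A contact sphere is in particular a coframe, so it has an obvious invariant:
its homotopy class as a coframe. On open manifolds this is the only
deformation invariant, by Gromov's $h$-principle~\cite{grom86}. For a single
contact structure on a closed manifold, Eliashberg~\cite{elia89} found a
class of structures, the overtwisted ones, which are likewise classified by
homotopy theory; see \cite{bem15} for higher dimensions. Our aim is to prove
the corresponding theorem for contact spheres. It cannot be obtained by
applying Eliashberg's theorem to the family $\ker\alpha_\xi$, since that would
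destroy the linear dependence on~$\xi$. Nor do contact spheres have a Darboux
or a Gray theorem.

The proof uses curves along which the coframe has a constant value on the
velocity vector. If one adds to $\alpha_3$ a small $1$-form whose differential
is a large area form transverse to $\ker\alpha_1\cap\ker\alpha_2$, then
$\alpha_3\wedge d\alpha_3$ increases, while the other products
$\alpha_i\wedge d\alpha_j$ hardly change. By Stokes' theorem such a $1$-form
must have poles. They lie along a fine lattice of arcs, where the coframe has
what a crystallographer would call a screw dislocation. In
Section~\ref{section:stab} we show that each dislocation can be absorbed by
one stabilisation. This gives an $h$-principle up to an uncontrolled number of
stabilisations (Sections \ref{section:lattice} and~\ref{section:stable}).
Since a single stabilisation absorbs a dislocation of any length, we can
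construct contact spheres on a ball of arbitrary degree
(Section~\ref{section:degree}). From these we obtain a ball that can be
deformed to contain as many stabilisations as we please
(Section~\ref{section:class}).

The plan of concentrating all failure in standard holes, which are then filled
with the help of an overtwisted piece, is that of \cite{elia89,bem15}. Our
stabilisation is modelled on a contact $1$-handle followed by a cancelling
contact $(+1)$-surgery, cf.~\cite{dgs04}. The use of a fine lattice of local
modifications is reminiscent of Lohkamp's work~\cite{lohk94}.

\section{Statement of results}
Throughout, $M$ is a compact, connected, oriented $3$-manifold, $B^3$ is the
closed unit ball, and $G=\mathrm{GL}_3^+(\R)$. A {\bf coframe} is an
$\R^3$-valued $1$-form $\alpha$ with
$\alpha_1\wedge\alpha_2\wedge\alpha_3>0$. We set
\[ Q_\alpha(\xi):=\alpha_\xi\wedge d\alpha_\xi . \]
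After division by a volume form, this is a quadratic form in $\xi$ at each
point, or a function on $M\times S^2$. From now on, a contact sphere is a
coframe with $Q_\alpha>0$. These are the naturally ordered contact spheres
of~\cite{gego09} that induce the given orientation. Any contact sphere is of
this kind for a suitable orientation and choice of sign~$\pm\alpha$.

Families are parametrised continuously by compact polyhedra. A {\bf homotopy}
is a path of coframes, and a {\bf deformation} is a path of contact spheres.
If $\alpha$ is a contact sphere, so is $g\alpha$ for every constant $g\in G$.
We say that $\alpha$ {\bf contains} a contact sphere $\beta$ on $B^3$ if
$\iota^*\alpha=g\beta$ for some embedding $\iota\co B^3\to M$ and some
$g\in G$.

\begin{theorem}[The $h$-principle]
\label{thm:h}
There is a contact sphere $\aot$ on $B^3$ for which the following holds.
Let $A\supset\partial M$ be a closed subset of $M$ with connected complement,
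and let $\alpha^k$, $k\in K$, be a family of coframes on $M$ that are contact
spheres near~$A$.
\begin{itemize}
\item[{\rm (a)}] The family is homotopic, relative to $A$, to a family of
contact spheres.
\item[{\rm (b)}] Suppose that $\alpha^k$ is a contact sphere for $k$ in a
subpolyhedron $L\subset K$, and that $\iota^*\alpha^k=g_k\aot$ for all
$k\in K$, with $\iota\co B^3\to M\setminus A$ an embedding and $g_k\in G$.
Then the homotopy can be chosen to be constant for $k\in L$.
\end{itemize}
\end{theorem}

\begin{definition}
A contact sphere is {\bf overtwisted} if it can be deformed into one that
contains~$\aot$.
\end{definition}

In Section~\ref{section:stab} we define an explicit local modification
$\alpha\mapsto\sigma\alpha$, called stabilisation. Part (b) of the next
theorem describes overtwistedness without reference to the model~$\aot$.

\begin{theorem}[Classification]
\label{thm:class}
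Let $M$ be closed.
\begin{itemize}
\item[{\rm (a)}] Every homotopy class of coframes on $M$ contains an
overtwisted contact sphere, and this is unique up to deformation.
\item[{\rm (b)}] There is a number $N$, independent of $M$, such that the
following properties of a contact sphere are equivalent:
\begin{itemize}
\item[{\rm (i)}] it is overtwisted;
\item[{\rm (ii)}] for each $n$ it can be deformed into an $n$-fold
stabilisation;
\item[{\rm (iii)}] it can be deformed into an $N$-fold stabilisation.
\end{itemize}
\end{itemize}
\end{theorem}

Thus the deformation classes of overtwisted contact spheres are in bijection
with $[M,\SO(3)]$. Any two contact spheres that are homotopic as coframes
become deformation equivalent after $N$ stabilisations.

The theorem also determines which overtwisted contact structures occur in
contact spheres.

\begin{corollary}
\label{cor:contact}
Let $M$ be closed. The contact structures $\ker\alpha_\xi$ of an overtwisted
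contact sphere are overtwisted. A positive, cooriented, overtwisted contact
structure on $M$ belongs to a contact sphere if and only if its Euler class
is zero.
\end{corollary}

\begin{remark}
The standard contact sphere on $S^3$ consists of tight contact structures, so
uniqueness in Theorem~\ref{thm:class} fails without overtwistedness. Our proof
does not give the value of~$N$. We also leave open whether a contact sphere
must be overtwisted as soon as its contact structures are. In
Theorem~\ref{thm:h}(b) the ball $\iota(B^3)$ is not kept fixed during the
homotopy. In this respect the statement resembles the $h$-principle for loose
families of Engel structures~\cite{cpp20}.
\end{remark}

Call an oriented $4$-manifold {\bf locally conformally hypersymplectic} if it
carries an $\R^3$-valued $2$-form $\Omega$ with
$\Omega_\xi\wedge\Omega_\xi>0$ for $\xi\neq0$ and
$d\Omega=\vartheta\wedge\Omega$ for a closed $1$-form~$\vartheta$.

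\begin{corollary}
\label{cor:four}
A closed, oriented $4$-manifold that fibres over the circle is locally
conformally hypersymplectic if and only if it is spin.
\end{corollary}

This contrasts with two rigidity results. If $\Omega$ is locally conformal to
a hyperk\"ahler triple, the manifold is a torus, a K3 surface or a Hopf
surface~\cite{boye88}; compare Theorem~\ref{thm:taut}. If $\vartheta=0$, then
Donaldson's conjecture~\cite{dona06}, for which a proof is given in the
preprint~\cite{open26}, says that the manifold admits a hyperk\"ahler
structure.

\section{Local models}
\label{section:local}

\subsection{Cutting off}
For $\R^3$-valued $1$-forms $\alpha$ and $\beta=\alpha+\nu$, and a
function~$\chi$, we have
\[ Q_{\alpha+\chi\nu}=(1-\chi)Q_\alpha+\chi Q_\beta
+\alpha_\xi\wedge d\chi\wedge\nu_\xi-\chi(1-\chi)\,\nu_\xi\wedge d\nu_\xi . \]
Suppose that $\nu$ vanishes at all points of $S$, where $S$ is a point or a
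curve. Let $r$ be a radial coordinate about~$S$, so that $|\nu|=O(r)$. Fix a
smooth function $\chi_0\co\R\to[0,1]$ equal to $1$ near $(-\infty,0]$ and to
$0$ near $[1,\infty)$. For $\Lambda>1$ and $\eta>0$ put
\[ \chi_{\Lambda,\eta}(r):=\chi_0\Bigl(\frac{\log(r/\eta)}{\log\Lambda}\Bigr). \]
Then $|d\chi_{\Lambda,\eta}|=O(1/(r\log\Lambda))$. Hence, for
$\chi=\chi_{\Lambda,\eta}$,
\begin{equation}
\label{eqn:cutoff}
Q_{(1-\chi)\alpha+\chi\beta}=(1-\chi)Q_\alpha+\chi Q_\beta
+O\Bigl(\frac1{\log\Lambda}+\Lambda\eta\Bigr).
\end{equation}
The implied constant depends only on $C^1$-bounds for $\alpha$ and~$\beta$.
The estimate persists when $\chi$ is multiplied by a $C^1$-bounded function
with values in $[0,1]$. This gives the following special case of a standard
flexibility lemma, cf.~\cite{baha22,grom86}.

\begin{lemma}
\label{lem:cutoff}
If two contact spheres agree at a point or along an embedded circle~$S$, then
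the first can be deformed, in an arbitrarily small neighbourhood of~$S$, so as
to agree with the second near~$S$.\qed
\end{lemma}

\subsection{Cylindrical models}
We use coordinates $(\zeta,z)$ on $\R^3=\C\times\R$, with
$\zeta=re^{\bi\theta}$. Given functions $\rho(r,z)$ and $v(r,z)$, consider
\begin{equation}
\label{eqn:cyl}
\alpha=\bigl(d\zeta-\bi\rho e^{\bi\theta}\gamma,\;\gamma\bigr),
\qquad\gamma=dz+v\,d\theta .
\end{equation}
Write $\xi_1+\bi\xi_2=(a+\bi b)e^{\bi\theta}$ and $c=\xi_3-\rho b$. Then
\[ \alpha_\xi=a\,dr+br\,d\theta+c\gamma,\qquad
d\alpha_\xi=(\rho a\,d\theta-b\,d\rho)\wedge\gamma+c\,d\gamma, \]
and so
\begin{equation}
\label{eqn:Qcyl}
Q_\alpha=\bigl(\rho a^2+r\rho_rb^2+v_rc^2+v\rho_z\,ab-v_z\,ac\bigr)\,
dr\wedge d\theta\wedge dz .
\end{equation}
The choice $\rho=r$, $v=r^2$ gives a smooth contact sphere $\beta^0$ on
$\R^3$, for which $Q$ is $a^2+b^2+2c^2$ times the Euclidean volume form.
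Along the $z$-axis it equals $(d\zeta,dz)$.

\subsection{Spherical models}
\label{section:spherical}
Let $x\in S^2\subset\R^3$, and let $dS$ be the area form. Given functions
$h(t)>0$ and $w(t)=w_1+\bi w_2\neq0$, we have a coframe
\begin{equation}
\label{eqn:sph}
\alpha=hx\,dt+w_1\,dx+w_2\,x\times dx
\end{equation}
on $\R\times S^2$, oriented by $dt\wedge dS$. Let $f=\langle\xi,x\rangle$ and
$\lambda=\langle\xi,x\times dx\rangle$, and put $\xi^\top=\xi-fx$. From
$d\lambda=2f\,dS$ and $df\wedge\lambda=-|\xi^\top|^2dS$ we obtain
\begin{equation}
\label{eqn:Qsph}
Q_\alpha=\Bigl(2hw_2\langle\xi,x\rangle^2
+(hw_2+w_1w_2'-w_2w_1')\,|\xi^\top|^2\Bigr)\,dt\wedge dS .
\end{equation}
The {\bf standard contact sphere} on $\R^3$ is $\astd=dy+y\times dy$,
see~\cite{gego09}. Under $y=tx$ it corresponds to $h=1$, $w=t+\bi t^2$. This
holds for both signs of~$t$.

\begin{lemma}
\label{lem:inflate}
Any contact sphere can be deformed, inside a given ball, so as to contain
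$\astd|_{B^3}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cutoff} we may assume that it equals $g\astd$ on a small
ball $\{0\le t\le3t_0\}$. On $\{t\le t_0\}$ replace $\astd$ by its pull-back
under a dilation, with the factor increasing from $1$ to $1/t_0$. On
$[t_0,2t_0]$ interpolate $w$ within the upper half-plane, and take $h$ so
large that (\ref{eqn:Qsph}) is positive.
\end{proof}

Two balls carrying $\astd$ can be joined by a {\bf neck}, that is, a connected
sum at their centres; compare~\cite{gego97}. Take $w_1=t$. Let $w_2>0$ satisfy
$tw_2'>0$ for $t\ne0$, and let $h\ge1$ satisfy $h(0)>1$. For
$|t|\ge\varepsilon$ we require $w_2=t^2$ and $h=1$. The second coefficient in
(\ref{eqn:Qsph}) is then $(h-1)w_2+tw_2'>0$. So we have a contact sphere whose
ends $t<-\varepsilon$ and $t>\varepsilon$ are glued to the two balls by
$y=tx$.

Two coframes on a ball that agree near the boundary differ by an element of
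$\pi_3(G)\cong\Z$, their relative {\bf degree}. The degree is additive, and it
vanishes exactly when the coframes are homotopic relative to the boundary. As
generator we take the rotation about $x$ through an angle that increases from
$0$ to $2\pi$ across a spherical shell. Thus, if $w$ in (\ref{eqn:sph}) is
altered on a compact interval, the degree is the change in its winding number.

\section{Stabilisation}
\label{section:stab}

\subsection{Absorbing a dislocation}
For $T\ge1$ set $\varphi_T(z)=\chi_0(2|z|-2T)$. This function equals $1$ for
$|z|\le T$ and $0$ for $|z|\ge T+1/2$. Let $\beta^\delta$ be the form
(\ref{eqn:cyl}) with
\[ \rho=r,\qquad v=r^2-\delta\varphi_T(z). \]
For $\delta>0$ it is singular along a segment of the axis, but smooth near the
boundary of
\[ Z=Z_{T,\eta}:=\{r\le\eta,\ |z|\le T+3\}. \]

\begin{proposition}
\label{prop:model}
There are a constant $c_0>0$ and a continuous family of contact spheres
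$\mu_{T,\eta,\delta}$ on $Z_{T,\eta}$, defined for
\[ T\ge1,\qquad0<\eta\le c_0,\qquad0\le\delta\le c_0\eta, \]
such that $\mu_{T,\eta,\delta}=\beta^\delta$ near $\partial Z_{T,\eta}$.
\end{proposition}

\begin{proof}
We close up the axis by a neck, and then cancel the neck by a surgery along
the resulting circle.

{\em The neck.} Start with $\beta^0$. Near each of the points
$p_\pm=(0,\pm(T+5/2))$, use Lemma~\ref{lem:cutoff} to make it equal to the
translate of $\astd$ centred there. Both forms take the value $e_3$ on
$\partial_z$ along the axis, and hence so does the interpolation. Join $p_+$
and $p_-$ by a small neck, with the end $t<0$ at~$p_+$. The axis between these
points and the line $x=e_3$ in the neck form a circle~$\Gamma$. It meets the
sphere $t=0$ transversely in one point, and the contact sphere maps its
tangent vectors to positive multiples of~$e_3$.

There are therefore tubular coordinates $(\zeta,z)$ about $\Gamma$, with
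$z\in\R/\ell\Z$ and $\ell\ge6$, in which the contact sphere equals
$(d\zeta,dz)$ along~$\Gamma$. We choose them to extend the old coordinates on
$|z|\le T+2$. By Lemma~\ref{lem:cutoff} we make the contact sphere equal to
$\beta^0$ on a solid torus $\{r\le\eta'\}$, where $0<\eta'\le\eta/16$. Nothing
has been changed on $\{r\le\eta,\ |z|\le T+2\}$.

{\em The dislocation.} We have no lower bound on $\eta'$, so the following
estimates must not depend on it. Write $\varphi=\varphi_T$ and
$\psi=\varphi_{T+1}$, both extended by zero over $\R/\ell\Z$. There is a
universal constant $C$ with $\psi'^2\le C$ and $\varphi'^2\le C\varphi$; the
latter holds because $\varphi$ is non-negative with bounded second derivative.

Choose a function $\rho_1(r)\ge r$ with $\rho_1'\ge1/4$ such that
\[ \rho_1=r\ \mbox{ for }r\le\eta'/2\mbox{ and for }r\ge\eta/2,
\qquad\rho_1\ge\eta/8\ \mbox{ for }r\ge\eta' . \]
Let $f_1(r)\in[0,1]$ equal $1$ for $r\le\eta/2$ and $0$ for $r\ge3\eta/4$. Let
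$f_2(r)$ be non-decreasing, equal to $0$ for $r\le\eta'/4$ and to $1$ for
$r\ge\eta'/2$. Put
\[ u(r)=\delta\Bigl(1+\int_r^\eta\frac{f_1}{\rho_1}\Bigr). \]
For $r\ge\eta'/4$ the integral is at most $\log4+8$. So there
$u\le11\delta<\ell/2\pi$, provided $c_0$ is small. On
\[ \bigl(\{r\le\eta,\ |z|\le T+2\}\cup\{r\le\eta'\}\bigr)\setminus\Gamma \]
we replace $\beta^0$ by the form (\ref{eqn:cyl}) with
\[ \rho=(1-\psi)r+\psi\rho_1,\qquad
v=r^2-f_2u\varphi-(1-f_2)\frac{\ell}{2\pi}. \]
This fits smoothly with the contact sphere on the remainder, and it equals
$\beta^\delta$ for $r\ge3\eta/4$. We have $\rho\ge r$, $\rho_r\ge1/4$, and
\[ v_r\ge2r+\frac{\delta f_1f_2\varphi}{\rho_1},\qquad
v_z^2\le121C\delta^2f_2\varphi . \]

We check that (\ref{eqn:Qcyl}) is positive definite. The diagonal
coefficients are positive, and $v_z$ and $\rho_z$ have disjoint supports.
Where $v_z\neq0$ we have $\rho=\rho_1$, so
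\[ 4\rho v_r\ge8r^2+4\delta f_1f_2\varphi . \]
This exceeds $v_z^2$ for $r\le\eta/2$ if $121C\delta\le4$, and for
$r\ge\eta/2$ if $121C\delta^2<2\eta^2$. Where $\rho_z\ne0$ we have $v=r^2$, so
\[ v^2\rho_z^2\le C\eta^2r^4<r^2\le4r\rho\rho_r \]
if $C\eta^4<1$. All three conditions hold when $c_0$ is small.

{\em The surgery.} For $r\le\eta'/4$ we have $\rho=r$ and
$\gamma=dz'+r^2d\theta$, where
\[ z'=z-\frac{\ell\theta}{2\pi}\in\R/\ell\Z . \]
So our form is $\beta^0$ in the coordinates $(\zeta,z')$, and it extends
smoothly when we fill in the circle $\zeta=0$ in these coordinates. The new
meridian runs once along~$\Gamma$, so this is an integral surgery. Since
$\Gamma$ crosses the neck once, the surgery cancels the neck. The resulting
manifold is thus diffeomorphic to $Z$ relative to a neighbourhood of the
boundary.

All choices were subject either to convex conditions or to smallness
conditions that are locally uniform in $(T,\eta)$. They can therefore be made
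smoothly in $(T,\eta)$ and independently of~$\delta$. The manifolds obtained
form a bundle over the contractible space of pairs $(T,\eta)$, trivialised
near the boundary. Hence the identifications with $Z_{T,\eta}$ can be chosen
smoothly as well.
\end{proof}

\subsection{Probes}
Fix an auxiliary Riemannian metric on $M$, and let $\alpha$ be a coframe.

\begin{definition}
A {\bf probe} for $\alpha$ is a triple $(p,g,T)\in M\times G\times[1,\infty)$
such that the integral curve $z\mapsto p(z)$ of the vector field
$\alpha^{-1}(ge_3)$ with $p(0)=p$ is embedded in the interior of $M$ for
$|z|\le T+4$. This arc is the {\bf axis} of the probe.
\end{definition}

The map
\[ (\zeta,z)\longmapsto\exp_{p(z)}\bigl(\alpha^{-1}g(\zeta,0)\bigr) \]
defines coordinates near the axis. They depend only on the values of $\alpha$
along the axis, and there $\alpha=g\beta^0$. Given $\Lambda$ and $\eta$, we
call $\{r\le\Lambda\eta,\ |z|\le T+4\}$ the {\bf tube} and $Z_{T,\eta}$ the
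{\bf core} of the probe. Put
\begin{equation}
\label{eqn:chi}
\chi=\chi_{\Lambda,\eta}(r)\,\chi_0(|z|-T-3).
\end{equation}

\begin{definition}
The {\bf stabilisation} of $\alpha$ along the probe equals $g\mu_{T,\eta,0}$
on the core, and $(1-\chi)\alpha+\chi g\beta^0$ elsewhere.
\end{definition}

It is always understood that $\Lambda$ is large and $\Lambda\eta$ is small.
Then the stabilisation is a contact sphere on the core, and $C^0$-close to
$\alpha$ outside it. By (\ref{eqn:cutoff}), the inequality $Q>0$ is preserved
on any given compact subset of $M\times S^2$ on which it holds. All this is
uniform in compact families of coframes and probes.

A probe can be shrunk along its axis by replacing $g$ with $\varepsilon g$.
After that, $p$, $g$ and $T$ can be varied along any given path. Hence, if
$M\setminus A$ is connected, stabilisation in $M\setminus A$ is a well-defined
operation $\sigma$ on deformation classes of contact spheres relative to~$A$,
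and on homotopy classes of coframes. By continuity, the degree of
$\mu_{T,\eta,0}$ relative to $\beta^0$ is a constant~$d_0$. So {\em every
stabilisation has degree $d_0$, whatever its length}. We shall not need the
value of~$d_0$.

\section{Lattices of dislocations}
\label{section:lattice}
Let $\alpha$ be a coframe, and $\pi=(\pi_1,\pi_2)$ a submersion from an open
subset of $M$ to~$\R^2$. A {\bf cell} is a smooth family of probes
$(p_b,g_b,T)$, indexed by a closed disc $D\subset\R^2$, such that the axis of
the probe $b$ lies in $\pi^{-1}(b)$. The axes sweep out a region with
coordinates $(b,z)$, and we require $d\pi_1\wedge d\pi_2\wedge dz>0$. Each cell
comes with a {\bf weight}, a smooth function $\kappa\ge0$ supported in the
interior of~$D$. We set
\[ F=\kappa(b)\varphi_T(z)\,g_be_3,\qquad
P(\xi)=\kappa(b)\varphi_T(z)\,\langle\xi,g_be_3\rangle^2\,
d\pi_1\wedge d\pi_2\wedge dz , \]
both extended by zero. Since $\alpha(\partial_z)=g_be_3$, we have
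\begin{equation}
\label{eqn:P}
P(\xi)=\langle\xi,F\rangle\,\alpha_\xi\wedge d\pi_1\wedge d\pi_2 .
\end{equation}
The next lemma says that, at the price of finitely many stabilisations, the
non-negative form $P$ can be added to~$Q_\alpha$.

Consider finitely many cells, indexed by~$j$, for the same~$\pi$. Choose
points $b_j\in\R^2$ that are distinct modulo~$\Z^2$. For $s>0$, the probes of
the $j$th cell with $b\in s(b_j+\Z^2)$ will be called {\bf lattice probes}.

\begin{lemma}
\label{lem:lattice}
Let $\Pi\subset M\times S^2$ be a compact set on which $Q_\alpha+\sum P_j>0$.
There are constants $\Lambda$ and $c$ such that, for small $s$ and $\eta=cs$,
the tubes of the lattice probes have disjoint images under~$\pi$, and there is
a coframe $\widehat\alpha$ with the following properties.
\begin{itemize}
\item[{\rm (i)}] $Q_{\widehat\alpha}>0$ on $\Pi$, and $\widehat\alpha$ is a
contact sphere on the cores.
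\item[{\rm (ii)}] Outside the cores, $\widehat\alpha-\alpha=O(s)$. Outside the
cells and tubes, $\widehat\alpha=\alpha$.
\item[{\rm (iii)}] $\widehat\alpha$ depends continuously on $\alpha$, the
probes and the weights. If $\kappa_j=0$, then $\widehat\alpha$ is obtained by
ignoring the $j$th cell and then stabilising along its lattice probes.
\end{itemize}
The constants and the bound on $s$ depend only on the lower bound on $\Pi$, on
local bounds for the data and their derivatives, and on a radius up to which
the probe coordinates are embeddings. In particular, they are uniform in
compact families, and they do not involve~$T$.
\end{lemma}

\begin{proof}
On the torus $\R^2/\Z^2$ choose disjoint discs of radius $r_0$ about
the~$b_i$, with polar coordinates $(R,\theta_0)$. For each $j$ there is a
primitive $\omega_j$ of the area form on the complement of $b_j$ that equals
\[ \Bigl(\frac{R^2}2-\frac1{2\pi}\Bigr)d\theta_0\ \mbox{ on the $j$th disc},
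\qquad\frac{R^2}2\,d\theta_0\ \mbox{ on the other discs}. \]
Indeed, the only obstruction comes from Stokes' theorem, and it vanishes
because the torus has area~$1$. Let $\omega_j^s$ be $s^2$ times the pull-back
of $\omega_j$ under $b\mapsto b/s$. This is a primitive of the area form on
$\R^2\setminus s(b_j+\Z^2)$. Outside the tubes we define
\[ \widehat\alpha=\alpha+\sum_jF_j\,\pi^*\omega_j^s . \]
For fixed $\Lambda$ and $c$ we have there $\pi^*\omega_j^s=O(s)$ on the
support of~$F_j$. By (\ref{eqn:P}),
\[ Q_{\widehat\alpha}=Q_\alpha+\sum P_j+O(s). \]

Now consider a lattice probe $(p_b,g,T)$ of the $j$th cell, and write
$(R,\theta_0)$ for the polar coordinates of $\pi-b$. Where $R<r_0s$, the
formula above reads $\areg-\frac{s^2}{2\pi}F_j\,d\theta_0$, with
\[ \areg=\alpha+\sum_iF_i\,\frac{R^2}2\,d\theta_0 . \]
The form $\areg$ is smooth and $C^1$-bounded independently of~$s$. It equals
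$\alpha$ along the axis, and $Q_{\areg}=Q_\alpha+\sum P_i+O(s)$. Let $\chi$ be
as in~(\ref{eqn:chi}). By (\ref{eqn:cutoff}) we can fix $\Lambda$,
independently of $s$, such that
\[ \alpha':=(1-\chi)\areg+\chi g\beta^0 \]
has $Q_{\alpha'}$ bounded below on $\Pi$ by a positive constant whenever $s$
is small and the tube lies in $\{R<r_0s\}$. We then fix $c$ so small that this
inclusion holds for $\eta=cs$.

Put $\delta=s^2\kappa_j(b)/2\pi$. For small $s$ we have $\delta\le c_0\eta$,
and on the core we set $\widehat\alpha=g\mu_{T,\eta,\delta}$. Near the
boundary of the core this equals
\[ g\beta^\delta=g\beta^0-\frac{s^2}{2\pi}F'\,d\theta,\qquad
F':=\kappa_j(b)\varphi_T(z)\,g(-\bi\zeta,1). \]
It remains to interpolate between $F'\,d\theta$ and $F_j\,d\theta_0$. The
functions $F'$ and $F_j$ agree along the axis, and both vanish on the part
$|z|\ge T+1$ of the tube. The angles $\theta$ and $\theta_0$ both wind once
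positively around the axis. So $\Theta=\theta-\theta_0$ lifts to a real
function of $(r,\theta,z)$, smooth up to $r=0$. With
$\Theta_0(z)=\Theta(0,0,z)$, both $\Theta-\Theta_0$ and $d\Theta_0$ are bounded
in terms of local data. The form
\[ \vartheta=d\theta_0+d\bigl(\chi(\Theta-\Theta_0)\bigr)+\chi\,d\Theta_0 \]
equals $d\theta$ near the core and $d\theta_0$ near the boundary of the tube.
For $r\ge\eta$, both $\vartheta$ and $d\vartheta=d\chi\wedge d\Theta_0$ are
$O(1/s)$. On the tube minus the core we define
\[ \widehat\alpha=\alpha'-\frac{s^2}{2\pi}
\bigl((1-\chi)F_j+\chi F'\bigr)\,\vartheta . \]
Since $F'-F_j=O(r)$, the function in brackets is $C^1$-bounded. So
$\widehat\alpha-\alpha'$ and its differential are $O(s)$, and
$Q_{\widehat\alpha}=Q_{\alpha'}+O(s)$. This proves~(i). Properties (ii)
and~(iii) can be read off from the formulae, and (ii) shows that
$\widehat\alpha$ is a coframe outside the cores.
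\end{proof}

\section{A stable $h$-principle}
\label{section:stable}
Let $A$ and $\alpha^k$, $k\in K$, be as in Theorem~\ref{thm:h}, and suppose
that $\alpha^k$ is a contact sphere for $k$ in a closed, possibly empty
set~$L$. Assume that $\alpha^k=g_k\beta$ on some ball
$B\subset M\setminus A$, with $\beta$ a fixed contact sphere. In the interior
of $B$ choose disjoint round closed balls $B_1,B_2,\ldots$ that converge to a
point outside all of them. Write $\sigma^n\alpha^k$ for the family obtained by
stabilising $\beta$ once in each of $B_1,\ldots,B_n$.

\begin{proposition}
\label{prop:stable}
For some $n$, the family $\sigma^n\alpha^k$ is homotopic to a family of
contact spheres by a homotopy that is constant near $A$ and a deformation for
$k\in L$.
\end{proposition}

\begin{proof}
We proceed by finitely many {\em moves}. A move stabilises the current family
in the next few unused balls $B_\nu$, and then applies a homotopy. This
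homotopy has to be a deformation for $k\in L$, and constant near $A$ and near
the closure of the union of the balls that are still unused. Moves can be
concatenated, because the stabilisations of later moves can be inserted into
the earlier homotopies.

Let $V_i=\mathrm{span}(e_1,\ldots,e_i)$. Call $(p,k)\in M\times K$
{\em $i$-positive} if $Q_{\alpha^k}$ is positive definite on $V_i$ at~$p$. It
suffices to pass, for $i=1,2,3$, from a family that is everywhere
$(i-1)$-positive to one that is everywhere $i$-positive. Let $X$ be the vector
field, depending on $k$, on which the current coframe takes the value~$e_i$.

\vspace{2mm}

{\em Reduction to a cube.} Cover the points that are not $i$-positive by the
interiors of finitely many compact sets $E\subset\mathrm{Int}(W)\times K$.
Here $W=[0,1]^2\times[0,1]$ is a positively oriented coordinate cube in $M$,
depending on $E$, and disjoint from $A$ and the closure of the unused balls.
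We choose it such that its last coordinate $t$ satisfies $dt(X)>0$ on~$E$.

We shall prove the following claim. {\em Suppose that each point of $E$ is
$i$-positive or satisfies $dt(X)>0$. Then there is a move that makes all of
$E$ $i$-positive and preserves $Q>0$ on any given compact set
$\Pi_0\subset M\times K\times S^2$ where it holds. At each point of
$M\times K$, the new coframe either has $Q>0$ or is as close to the old one as
we wish.}

The claim can be applied to the sets $E$ in turn. By the choice of $\Pi_0$ we
preserve $(i-1)$-positivity everywhere, and $i$-positivity outside the
interiors of the sets not yet treated. On each of those sets the points with
$dt(X)\le\varepsilon$ are $i$-positive for some $\varepsilon>0$, and we
preserve this too. Then the hypothesis of the claim remains valid.

\vspace{2mm}

{\em Choice of cells.} Let $E_0\subset E$ be the compact set of points that
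are not $i$-positive. Choose vector fields $Y_k$ on $W$ with $dt(Y_k)=1$ that
equal $\partial_t$ near $\partial W$ and are positive multiples of $X$
near~$E_0$. Following $Y_k$ down to $t=0$ defines submersions
$\pi^k\co W\to[0,1]^2$.

Each point of $E_0$ is the centre of a cell for $\pi^k$ in the interior
of~$W$, defined for $k$ in a compact contractible neighbourhood. To see this,
take $T=1$, let the $p_b$ fill a small disc in a level set of~$t$, and let $g$
be a small positive multiple of the cyclic permutation matrix with
$e_3\mapsto e_i$. The form $P$ of such a cell is a multiple of~$\xi_i^2$.

Select finitely many of these cells, with parameter sets~$K_j'$. Choose
weights $\kappa_j(b,k)$ that vanish for $k$ outside a compact set
$K_j\subset\mathrm{Int}(K_j')$, such that $\sum P_j(e_i)>0$ on~$E_0$. The form
$Q$ is positive definite on the hyperplane $\xi_i=0$ of~$V_i$. After
multiplying the weights by a large constant, $Q+\sum P_j$ is therefore
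positive definite on $V_i$ at all points of~$E$.

Introduce a homotopy parameter $\tau\in[0,1]$. Multiply the weights by a
non-negative function of $\tau$ that is $0$ for $\tau\le2/3$ and $1$ at
$\tau=1$. Let $\Pi\subset M\times K\times S^2\times[0,1]$ be the union of
\[ \Pi_0\times[0,1],\qquad M\times L\times S^2\times[0,1],\qquad
E\times(V_i\cap S^2)\times\{1\}. \]
Then $Q+\sum P_j>0$ on~$\Pi$. Apply Lemma~\ref{lem:lattice}, with constants
that are uniform over the~$K_j'$, using the $j$th cell when $(k,\tau)$ lies in
$R_j:=K_j\times[1/2,1]$. The resulting family has the required positivity, but
it is discontinuous. By part (iii) of the lemma, the only discontinuity is
that stabilisations along the lattice probes of the $j$th cell appear suddenly
on the frontier of~$R_j$.

\vspace{2mm}

{\em Supplying the stabilisations.} Assign to each lattice probe its own
unused ball~$B_\nu$. We remove the discontinuities one at a time. Consider a
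lattice probe of the $j$th cell, lying over~$b$, and set
$R_j'=K_j'\times[1/4,1]$. For $(k,\tau)\notin R_j$ we stabilise the current
coframe along a variable probe. As $(k,\tau)$ passes from $R_j$ to the
frontier of $R_j'$, measured by a Urysohn function, we do the following in
succession.
\begin{itemize}
\item[(1)] Keep the lattice probe, but increase $\Lambda$ and decrease
$\Lambda\eta$ as far as the later steps require. The estimate for
$Q_{\alpha'}$ in the proof of Lemma~\ref{lem:lattice} remains valid.
\item[(2)] Shrink the probe along its axis.
\item[(3)] Move its base point down the orbit of $Y_k$ to $(b,0)$. From there,
move it to the centre of $B_\nu$ along a fixed path that avoids $A$, the other
unused balls with their limit point, and the rest of~$W$. Such a path exists
because $M\setminus A$ is connected.
\item[(4)] Deform its matrix to a small constant multiple of~$g_k$. This is
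possible because $K_j'$ is contractible and $G$ is connected.
\end{itemize}
Outside $R_j'$ we use the final probe, which gives a stabilisation of $\beta$
in $B_\nu$, multiplied by~$g_k$.

If the probe has been shrunk sufficiently, it stays away from the tubes of all
other lattice probes, whose images under $\pi^k$ do not contain~$b$. So the
family is continuous near the moving probe, and those other tubes are not
disturbed. The moving probes form a compact family. Hence we can preserve
$Q>0$ on $\Pi$ and on all earlier cores, while the coframe changes arbitrarily
little outside the new core.

When all lattice probes have been treated, the family is continuous. At
$\tau=0$ it is the original family stabilised in the assigned balls. This is
the move required by the claim.
\end{proof}

\section{Contact spheres of arbitrary degree}
\label{section:degree}
Stabilisation may change the homotopy class of a coframe. The following
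proposition allows us to compensate for this.

\begin{proposition}
\label{prop:degree}
Given a contact sphere on a ball and an integer~$m$, there is a contact sphere
that agrees with it near the boundary and has relative degree~$m$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:inflate} it is enough to consider $\astd$ on $B^3$, and the
set of degrees that can be realised is closed under addition. So it suffices
to realise $-1$ and one positive integer.

\vspace{2mm}

{\em Degree $-1$.} On the unit quaternions write
$\overline q\,dq=\lambda_1\bi+\lambda_2\bj+\lambda_3\bk$, so that
$d\lambda_1=-2\lambda_2\wedge\lambda_3$, and cyclically. For
\[ \alpha=q\,(l_1\lambda_1\bi+l_2\lambda_2\bj+l_3\lambda_3\bk)\,\overline q \]
with constants $l_i$, the $\bi$-component of $\overline q\,(d\alpha)\,q$ is
$2(l_2+l_3-l_1)\lambda_2\wedge\lambda_3$. Summing over cyclic permutations, we
find
\[ Q_\alpha=2\sum l_i(l_j+l_k-l_i)\,(\overline q\xi q)_i^2\;
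\lambda_1\wedge\lambda_2\wedge\lambda_3 . \]
So $l=(1,1,-1)$ gives a contact sphere $\alpha_+$ for the orientation
$-\lambda_1\wedge\lambda_2\wedge\lambda_3$. It is one of the invariant contact
spheres studied in~\cite{zess05}. A path of invertible matrices from
$\mathrm{diag}(1,1,-1)$ to $-I$ yields a homotopy from $\alpha_+$ to the
coframe $\alpha_-=-dq\,\overline q$. With $q=\exp(-tx)$, $0\le t\le\pi$, the
latter has the form (\ref{eqn:sph}) with $h=1$ and $w=e^{-\bi t}\sin t$.

Multiply the homotopy by a path in $G$ to make it constant at the pole
$t=\pi$, and then cut it off to equal $\astd$ near that pole. By
Lemma~\ref{lem:cutoff}, its initial coframe is still a contact sphere. Now
join the pole to the centre of $B^3$ by a neck, with the negative end
in~$S^3$. From $\alpha_+$ we obtain a contact sphere on a ball, homotopic
relative to the boundary to the coframe obtained from~$\alpha_-$. That coframe
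is of the form (\ref{eqn:sph}) throughout. The argument of $w$ decreases from
$0$ to about $-\pi$ on~$S^3$. In the neck, $w$ passes through the upper
half-plane, and its argument reaches about~$-2\pi$. So the degree is~$-1$.

\vspace{2mm}

{\em Positive degree.} Choose a $1$-periodic function
$\widetilde w\co\R\to\C\setminus\{0\}$ of winding number $1$ that equals
$t+\bi t^2$ near $t=1/2$ and satisfies
\[ \widetilde w_2+\widetilde w_1\widetilde w_2'-\widetilde w_2\widetilde w_1'
=\widetilde w_2+|\widetilde w|^2(\arg\widetilde w)'>0 . \]
For this we let the argument increase everywhere, and quickly where
$\widetilde w_2\le0$. Cut $B^3$ open along $t=1/2$ and insert $n$ periods of
$\widetilde w$, with $h=1$. This gives a coframe $\alpha^{(n)}$ of degree $n$
on a ball. By (\ref{eqn:Qsph}), it fails to be a contact sphere only because
of the coefficient of $\langle\xi,x\rangle^2$.

Since $\alpha^{(n)}(\partial_t)=x$, radial segments are axes of probes. Fix a
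small $\varepsilon>0$, and set $z=(t-(n+1)/2)/\varepsilon$ and
$T=n/(2\varepsilon)$. Then $\varphi_T(z)=1$ on the inserted shell. For
$H>2\max|\widetilde w_2|$, the form
\[ Q_{\alpha^{(n)}}+H\varphi_T\langle\xi,x\rangle^2\,dt\wedge dS \]
has a positive lower bound that is independent of~$n$.

Let $\omega_0$ be a $1$-form on $S^2$ with $d\omega_0\ge H\,dS$ near the north
pole. We obtain it by cutting off a primitive that vanishes at the pole, so we
can make $\omega_0$ arbitrarily small while $d\omega_0$ stays bounded. Put
$\alpha=\alpha^{(n)}+\varphi_Tx\,\omega_0$. This coframe still has degree~$n$
and satisfies $\alpha(\partial_t)=x$.

Let $\pi$ be an orientation-preserving identification of the complement of the
north pole with~$\R^2$. Choose a compactly supported $\kappa\ge0$ on $\R^2$
with
\[ d\omega_0+\varepsilon\kappa\,d\pi_1\wedge d\pi_2\ge H\,dS . \]
The radial probes over a large disc form a cell with weight $\kappa$, where
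$g_b\in\varepsilon\,\SO(3)$ is chosen smoothly with $g_be_3=\varepsilon x$.
Then
\[ Q_\alpha+P=Q_{\alpha^{(n)}}+\varphi_T\langle\xi,x\rangle^2\,dt\wedge
(d\omega_0+\varepsilon\kappa\,d\pi_1\wedge d\pi_2)+O(|\omega_0|). \]
So we can fix $\omega_0$ and $\kappa$, independently of $n$, such that this is
uniformly positive.

Lemma~\ref{lem:lattice} now yields a contact sphere $\widehat\alpha$. We use
the product metric on the shell, so that all data are periodic in the middle
and independent of $n$ near the two ends. Hence $s$ can be chosen
independently of~$n$, and so can the number $n_0$ of lattice probes. Scaling
the weight to zero gives a homotopy from $\widehat\alpha$ to an $n_0$-fold
stabilisation of~$\alpha$. Thus $\widehat\alpha$ has degree $n+n_0d_0$, which
is positive for large~$n$.
\end{proof}

\section{Classification of overtwisted contact spheres}
\label{section:class}
We first prove the existence statement, which is then used to construct the
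model~$\aot$.

\begin{proof}[Proof of Theorem~\ref{thm:h}{\rm (a)}]
Take a ball $B^3\subset M\setminus A$. Since it is contractible, we may assume
after a homotopy that $\alpha^k=g_k\astd$ there. Choose disjoint balls $B_0$
and $B$ in its interior. Proposition~\ref{prop:stable}, applied with
$A\cup B_0$ in place of~$A$, gives a number $n$ and a homotopy from
$\sigma^n\alpha^k$ to a family of contact spheres.

This homotopy is constant on~$B_0$. Throughout it, replace $\astd|_{B_0}$ by a
contact sphere of relative degree $-nd_0$, which exists by
Proposition~\ref{prop:degree}. The initial family now differs from $\alpha^k$
by a modification of $\astd|_{B^3}$ of degree zero. So it is homotopic to
$\alpha^k$ relative to~$A$.
\end{proof}

We write $\sim$ for deformation equivalence on $B^3$ relative to the boundary.

\begin{proposition}
\label{prop:replicate}
There is a number $N$ such that $\aot:=\sigma^N\astd$ has the following
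property. For each $n\ge1$ there is a contact sphere $\beta_n$ on $B^3$ with
$\aot\sim\sigma^n\beta_n$. Moreover, $\beta_n=\astd$ on a collar of
$\partial B^3$ that is independent of~$n$.
\end{proposition}

\begin{proof}
Let $B'\subset B^3$ be a smaller concentric ball, identified with $B^3$ by a
dilation. There is a coframe on $B^3$ that equals $\astd$ near $\partial B^3$,
is a copy of $\astd|_{B^3}$ on~$B'$, and has degree $-d_0$ relative
to~$\astd$. By Theorem~\ref{thm:h}(a), with $A=\partial B^3\cup B'$, there is
a contact sphere $\beta$ with the same properties.

Now $\sigma\beta$ has degree zero, so it is joined to $\astd$ by a path of
coframes that is constant on a collar. Apply Proposition~\ref{prop:stable} to
this path, with $K=[0,1]$, $L=\{0,1\}$, $A=\partial B^3$, and $B$ in the
collar. For some $N$ we obtain a square of coframes, three sides of which
consist of contact spheres. Thus
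\[ \aot=\sigma^N\astd\sim\sigma^{N+1}\beta . \]

Let $\beta_1$ be obtained from $\beta$ by putting a copy of $\aot$ in~$B'$,
and $\beta_{n+1}$ by putting a copy of $\beta_n$ there. Moving $N$ of the
stabilisations into $B'$, we see that $\aot\sim\sigma\beta_1$. Suppose that
$\aot\sim\sigma^n\beta_n$. Carrying out this deformation inside $B'$ gives
$\beta_1\sim\sigma^n\beta_{n+1}$, and hence
$\aot\sim\sigma^{n+1}\beta_{n+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:h}{\rm (b)}]
Identify $B^3$ with its image under~$\iota$. Let $B_0$ be a smaller concentric
ball outside which $\aot$ and all $\beta_n$ equal~$\astd$. Apply
Proposition~\ref{prop:stable} with $A\cup B_0$ in place of $A$, and with $B$
in $B^3\setminus B_0$. This gives a number $n$ and a homotopy from
$\sigma^n\alpha^k$ to a family of contact spheres.

The homotopy is constant on $B_0$, so throughout it we may replace $g_k\aot$
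on $B_0$ by~$g_k\beta_n$. It then starts at the family that equals
$g_k\sigma^n\beta_n$ on $B^3$ and $\alpha^k$ elsewhere. By
Proposition~\ref{prop:replicate}, this family is reached from $\alpha^k$ by
deforming $\aot$ inside~$B^3$.

Altogether, $\alpha^k$ is homotopic relative to $A$ to a family of contact
spheres, by a homotopy that is a deformation for $k\in L$. By the usual
compression argument, based on the homotopy extension property of $(K,L)$, it
can be replaced by one that is constant for $k\in L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
(a) Any coframe is homotopic to one that equals $\aot$ on a ball. Existence
follows from Theorem~\ref{thm:h}(a), with this ball as~$A$.

Let $\alpha^0$ and $\alpha^1$ be homotopic overtwisted contact spheres. After
deformations, both contain~$\aot$. Any two orientation-preserving embeddings
of $B^3$ in $M$ are ambient isotopic, so we may assume that
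$\iota^*\alpha^k=g_k\aot$ for $k=0,1$ with the same~$\iota$. On $\iota(B^3)$,
a homotopy from $\alpha^0$ to $\alpha^1$ is given by a path of maps $B^3\to G$
with constant maps as endpoints. Since $B^3$ is contractible, we can arrange
that it is a path of constant maps. Theorem~\ref{thm:h}(b), with $K=[0,1]$ and
$L=\{0,1\}$, now gives a deformation from $\alpha^0$ to~$\alpha^1$.

(b) Proposition~\ref{prop:replicate} shows that (i) implies (ii), and (ii)
trivially implies~(iii). By Lemma~\ref{lem:inflate}, any contact sphere
$\alpha$ can be deformed to contain $\astd|_{B^3}$. Moving the stabilisations
into that ball, we see that $\sigma^N\alpha$ can be deformed to
contain~$\aot$. So (iii) implies~(i).
\end{proof}

\section{Contact structures and hypersymplectic structures}
\label{section:applications}
We end with the proofs of the two corollaries. The first uses two theorems of
Eliashberg. Positive overtwisted contact structures on a closed $3$-manifold
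are isotopic if they are homotopic as plane fields~\cite{elia89}. The positive
tight contact structure on $S^3$ is unique up to isotopy~\cite{elia92}.

\begin{proof}[Proof of Corollary~\ref{cor:contact}]
The map $\alpha\mapsto\ker\alpha_3$ identifies homotopy classes of coframes
and of plane fields on~$S^3$. So Theorem~\ref{thm:class} provides a contact
sphere on $S^3$ for which $\ker\alpha_3$ is overtwisted. Fix a ball in it that
contains an overtwisted disc.

By Theorem~\ref{thm:h}(a), every coframe on $M$ is homotopic to a contact
sphere $\alpha'$ that contains both this ball and~$\aot$. Any overtwisted
contact sphere in the same class is a deformation of~$\alpha'$. By Gray
stability, all its contact structures are overtwisted.

A contact structure in a contact sphere is trivialised by the other two forms,
so its Euler class is zero. Conversely, a cooriented contact structure with
vanishing Euler class is $\ker\alpha_3$ for some coframe~$\alpha$. If it is
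overtwisted, then it is isotopic to $\ker\alpha_3'$, with $\alpha'$ as above.
We transport $\alpha'$ by this isotopy.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:four}]
Let $X$ be the $4$-manifold. A form $\Omega$ as in the definition trivialises
the bundle $\Lambda^+$ of self-dual $2$-forms of a conformal structure. Then
$w_2(X)=w_2(\Lambda^+)=0$.

Conversely, suppose that $X$ is spin. We may assume that it is the mapping
torus of an orientation-preserving diffeomorphism $f$ of a closed, connected
$3$-manifold~$M$. The signature of a mapping torus is zero, so the tangent
bundle along the fibres has $w_2=0$ and $p_1=0$. An $\SO(3)$-bundle over a
closed, oriented $4$-manifold is determined by these two
classes~\cite{dowh59}, so this bundle is trivial. A trivialisation is a
homotopy from a coframe $\alpha^0$ on $M$ to~$f^*\alpha^0$.

By Theorem~\ref{thm:class} we may take $\alpha^0$ to be an overtwisted contact
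sphere. Then $f^*\alpha^0$ is overtwisted too, and the same theorem gives a
deformation $\alpha^t$ from $\alpha^0$ to~$f^*\alpha^0$. We make it smooth in
$t$ and constant near the ends, so that it defines an $\R^3$-valued $1$-form
$\alpha$ on~$X$. For a constant $C$ set $\Omega=d\alpha+C\,dt\wedge\alpha$.
Then $d\Omega=-C\,dt\wedge\Omega$ and, with $d_M$ the differential along the
fibres,
\[ \Omega_\xi\wedge\Omega_\xi=2\,dt\wedge\bigl(C\,Q_{\alpha^t}(\xi)
+\dot\alpha^t_\xi\wedge d_M\alpha^t_\xi\bigr). \]
For large $C$ this is positive for all $\xi\ne0$.
\end{proof}

\end{document}
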